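\documentclass{article}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\setenumerate[1]{label=(\arabic*)}
\newcommand{\CT}{\mathcal T}
\newcommand{\CY}{\mathcal Y}
\newcommand{\torso}[2]{#1[\![#2]\!]}

\begin{document}
\title{Quasi-$k$-Connected Components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grohe proved that every graph has a tree decomposition into quasi-4-connected minors, computable in cubic time. He asked for an extension to higher connectivity and for a faster algorithm. We give both. For every $k$, every graph has a tree decomposition of adhesion less than $k$ whose bags extend to topological subgraphs in which each separation of order $s<k$ cuts off only $O(s^{10})$ vertices. For $k=4$, we compute a decomposition of Grohe's kind, even with internally 4-connected torsos, in linear time.

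Our components capture all tangles of order $k$. We also show that every such tangle is carried by a topological subgraph with $O(k^{10})$ edges; the previous bound was $O(3^{k^{k^5}})$. In particular, the excluded minors for graphs of branch width at most $k$ have size polynomial in $k$.
\end{abstract}

\section{Introduction}

The blocks and the triconnected components of a graph are useful for two reasons. They are arranged in a tree, with small overlaps, and each of them is a well-connected graph that occurs in the original graph as a minor. Both decompositions can be found in linear time~\cite{HT}.

To describe what is known beyond this, we need some terminology. The \emph{adhesion} of a tree decomposition $(T,\beta)$ is the largest size of a set $\beta(s)\cap\beta(t)$ with $st\in E(T)$. The \emph{torso} $\torso GX$ of a set $X\subseteq V(G)$ is the graph on $X$ in which two vertices are adjacent if $G$ has a path between them with no inner vertex in $X$. A 3-connected graph is \emph{quasi-4-connected} if every separation $(A,B)$ of order $3$ satisfies $|A\setminus B|\le1$ or $|B\setminus A|\le 1$. Grohe~\cite{Gro} proved that every graph $G$ has a tree decomposition of adhesion at most $3$ whose torsos are minors of $G$ and are quasi-4-connected or complete of order at most $4$. He computed it in cubic time and related its torsos to the tangles of order $4$. He left two questions open. Are there ``quasi-$k$-connected components'' for $k\ge5$? Can the decomposition be computed in linear time?

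For a function $f$, call a graph \emph{quasi-$k$-connected with slack $f$} if every separation $(A,B)$ of order $s<k$ satisfies
\[
\min\{|A\setminus B|,\,|B\setminus A|\}\le f(s).
\]
For $k\ge5$, the literal analogue of Grohe's theorem is false, whatever the slack: the torsos cannot be required to be minors (Proposition~\ref{prop:torso}). We therefore let a component keep a few vertices from each piece that is cut off from its bag. With this change there is a decomposition theorem for every $k$, and all its bounds are polynomial.

Call $X\subseteq V(G)$ \emph{$k$-well-linked} in $G$ if every separation $(A,B)$ of order $s<k$ satisfies $|A\cap X|\le s$ or $|B\cap X|\le s$. By Menger's theorem, this says that any two subsets of $X$ of the same size $\ell\le k$ are joined by $\ell$ disjoint paths. The terminology for tangles is recalled in Section~\ref{sec:tangles}.

\begin{theo}[Decomposition Theorem]\label{theo:dec}
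There is a constant $c$ such that for every $k\ge3$, every graph $G$ has a tree decomposition $(T,\beta)$ of adhesion less than $k$ and topological subgraphs $H_t$, for $t\in V(T)$, with the following properties.
\begin{enumerate}
\item $H_t$ contains $G[\beta(t)]$ and has at most $ck^{10}$ vertices in each connected component of $G\setminus\beta(t)$.
\item $H_t$ is quasi-$k$-connected with slack $f(s)=cs^{10}$, and $\beta(t)$ is $k$-well-linked in $H_t$.
\item Distinct $G$-tangles of order $k$ point to distinct nodes. A tangle that points to $t$ is the lifting of an $H_t$-tangle. If no tangle points to $t$, then $|\beta(t)|\le 3k-3$.
\end{enumerate}
\end{theo}

We call the graphs $H_t$ the \emph{quasi-$k$-connected components} of the decomposition. The exponent $10$ is probably not optimal, but it cannot be lowered below $2$, even for planar graphs (Proposition~\ref{prop:lower}).

For $k=4$ no additional vertices are needed, and here we strengthen Grohe's theorem in its original form. Call a 3-connected graph \emph{internally 4-connected} if for every proper separation $(A,B)$ of order $3$, the set $A\cap B$ is independent and one of $A\setminus B$, $B\setminus A$ is a single vertex. (We do not exclude $K_4$ and $K_{3,3}$.) Such graphs are quasi-4-connected.

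\begin{theo}\label{theo:lin}
There is a deterministic linear time algorithm that, given a graph $G$, computes a tree decomposition of adhesion at most $3$ such that every torso is a minor of $G$ and is internally 4-connected or complete of order at most $3$.
\end{theo}

The main work goes into the polynomial bounds. We isolate a condition under which an edge can be deleted without destroying a tangle, and we count the edges that violate it by linear algebra. This also yields a result of independent interest, the Correspondence Theorem~\ref{theo:corr}: every tangle of order $k$ is the lifting of a tangle of a topological subgraph with $O(k^{10})$ edges.

\subsection{Related work}

Carmesin and Kurkofka~\cite{CK4} proved that decompositions with internally 4-connected torsos exist, so what is new in Theorem~\ref{theo:lin} is the running time. Our algorithm starts from a lean tree decomposition, computed by Korhonen's algorithm~\cite{Kor}. The torsos of such a decomposition need not be minors of the graph. The idea of post-processing it is due to Kurkofka and Planken~\cite{KP}, who conjecture that this gives a linear time algorithm for their canonical decomposition of 4-connected graphs. Canonical decompositions of 3-connected graphs are given in \cite{CK3,KP}. Ours, like Grohe's, are not canonical.

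For general $k$, tree decompositions that distinguish the tangles~\cite{RS} or have well-linked bags~\cite{CDHH} are well known. The connectivity of their bags is measured in the whole graph. Bourneuf, Carmesin, Kurkofka and Planken~\cite{BCKP} recently gave an approximate cactus decomposition for every $k$, with error bound $2^{(q+k)^{O(1)}}$ for $(q,k-1)$-unbreakable graphs. They also describe its highly connected bags by unbreakable minors. This is the closest precedent for Theorem~\ref{theo:dec} that we know.

Albrechtsen, von Bergen, Jacobs, Knappe and Wollan~\cite{ABJKW} proved that every tangle of order $k$ is the lifting of a tangle of a topological subgraph with $O(3^{k^{k^5}})$ edges. Geelen, Gerards, Robertson and Whittle~\cite{GGRW} bounded the size of the excluded minors for matroids of branch width $k$ by $(6^k-1)/5$; connectivity with a slack function already appears in their work. We know of no earlier subexponential bound for graphs.

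Our counting uses Mason's representation of gammoids~\cite{Mas}, in a form close to \cite{LLW}. Taking products of linear forms in such a representation is the method of Lov\'asz~\cite{Lov} and of the cut covering lemmas of Kratsch and Wahlstr\"om~\cite{KW}. The latter give graphs of polynomial size that preserve vertex cuts between terminals, but these graphs are not minors in general. Chekuri and Chuzhoy~\cite{CC} found topological subgraphs of polynomial size that preserve two given linkages.

\section{Preliminaries}\label{sec:prel}

Graphs are finite and simple unless stated otherwise; see \cite{Die} for background. We regard an edge as a set of two vertices. We write $E[A]$ for the set of edges contained in a vertex set $A$, and $V(F)$ for the set of endvertices of an edge set $F$. The neighbourhood of $A$ outside $A$ is $N(A)$, and $N[A]:=A\cup N(A)$. Connected components are identified with their vertex sets.

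A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and $E[A]\cup E[B]=E(G)$. Its \emph{separator} is $A\cap B$ and its \emph{order} is $|A\cap B|$. It is \emph{proper} if $A\setminus B$ and $B\setminus A$ are nonempty. For $F\subseteq E(G)$, let $\lambda_G(F):=|V(F)\cap V(E(G)\setminus F)|$. There is a separation of order $\lambda_G(F)$ whose sides contain $V(F)$ and $V(E(G)\setminus F)$, respectively. The function $\lambda_G$ is symmetric and submodular, and hence
\begin{equation}\label{eq:posi}
\lambda_G(F\setminus F')+\lambda_G(F'\setminus F)\le\lambda_G(F)+\lambda_G(F').
\end{equation}

As in \cite{Gro}, $H$ is a \emph{faithful minor} of $G$ if it has a model in $G$ with branch sets $(M_v)_{v\in V(H)}$ such that $v\in M_v$ for all $v$. To \emph{dissolve} a vertex of degree at most $2$ is to delete it and make its neighbours adjacent. The \emph{topological subgraphs} of $G$ are the graphs obtained by repeatedly deleting edges and dissolving vertices. Dissolving a non-isolated vertex contracts it onto a neighbour, so topological subgraphs come with faithful models.

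For an edge $st$ of a tree decomposition $(T,\beta)$, let $A_{st}$ be the union of the bags in the component of $T-st$ that contains $s$. Then $(A_{st},A_{ts})$ is a separation whose separator is the \emph{adhesion set} $\beta(s)\cap\beta(t)$. Suppose that $G_t\supseteq G[\beta(t)]$ is a graph on $\beta(t)$ in which all adhesion sets at $t$ are cliques. Then we may \emph{substitute} any tree decomposition of $G_t$ for the node $t$, attaching each former edge at $t$ to a bag that contains its adhesion set. The result is a tree decomposition of $G$ in which the former edges induce the same separations as before.

The bags of a $k$-lean tree decomposition are $k$-well-linked by definition. So the main theorem of \cite{Kor} implies the following; the existence statement is from \cite{CDHH}.

\begin{theo}[Korhonen~\cite{Kor}]\label{theo:lean}
There is a deterministic algorithm that, given $k$ and a graph $G$ with $n$ vertices and $m$ edges, computes in time $k^{O(k^2)}n+O(m)$ a tree decomposition of adhesion less than $k$ whose bags are $k$-well-linked in $G$.
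\end{theo}

\section{Tangles}\label{sec:tangles}

From now on, $k\ge3$. A \emph{$G$-tangle} of order $k$ is a set $\CT$ of separations of $G$ of order less than $k$ with the following properties.
\begin{enumerate}[label=(T.\arabic*),leftmargin=3.2em]
\item\label{t1} For every separation $(A,B)$ of order less than $k$, we have $(A,B)\in\CT$ or $(B,A)\in\CT$.
\item\label{t2} If $(A_i,B_i)\in\CT$ for $i=1,2,3$, then $G[A_1]\cup G[A_2]\cup G[A_3]\ne G$.
\end{enumerate}
All tangles below have order $k$. A vertex set is \emph{small} (for $\CT$) if it is a subset of $A$ for some $(A,B)\in\CT$. Nothing in this section is new, but we include the short proofs.

\subsection{Basic Facts}

\begin{lem}[\cite{RS,Ree}]\label{lem:basic}
Let $\CT$ be a $G$-tangle.
\begin{enumerate}
\item Every set of fewer than $k$ vertices is small.
\item There are no small sets $A_1,A_2,A_3$ with $E[A_1]\cup E[A_2]\cup E[A_3]=E(G)$.
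\item If $(A,B)$ has order less than $k$ and $E[A]\subseteq E[W]\cup E[W']$ for small sets $W,W'$, then $(A,B)\in\CT$.
\item For every set $S$ of fewer than $k$ vertices, $G\setminus S$ has a component $C(S)$ such that $V(G)\setminus C(S)$ is small. If $(A,B)\in\CT$ and $A\cap B\subseteq S$, then $A\cap C(S)=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $|W|<k$, then $(W,V(G))\in\CT$, because $V(G)$ is not small.

(2) If $(A,B)\in\CT$ and $v$ is isolated, then $(A\cup\{v\},B\setminus\{v\})\in\CT$. Otherwise $B\setminus\{v\}$, $A$ and $\{v\}$ would violate \ref{t2}. So we may add all isolated vertices to $A_1$, and then \ref{t2} applies.

(3) Otherwise $B,W,W'$ violate (2).

(4) If $(C\cup S,V(G)\setminus C)\in\CT$ for every component $C$ of $G\setminus S$, then by (3) and induction the same holds for every union of components. Then $V(G)$ is small, which is impossible. So $C(S)$ exists. If it meets $A$, then it lies in $A\setminus B$, and $A$ and $V(G)\setminus C(S)$ violate (2).
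\end{proof}

A tangle \emph{points to} a node $t$ of a tree decomposition if it contains $(A_{st},A_{ts})$ for all neighbours $s$ of $t$. Every tangle points to exactly one node $t$, and then $N[C]$ is small for each component $C$ of $G\setminus\beta(t)$. A separation \emph{distinguishes} two tangles if it belongs to just one of them.

\begin{theo}[Robertson and Seymour~\cite{RS}]\label{theo:tot}
Every graph $G$ has a tree decomposition such that any two distinct $G$-tangles of order $k$ are distinguished by some separation $(A_{st},A_{ts})$, and each separation $(A_{st},A_{ts})$ distinguishes two $G$-tangles of order $k$ that no separation of smaller order distinguishes.
\end{theo}

\subsection{Lifting}

Let $H$ be a faithful minor of $G$ with branch sets $M_v$. For $A\subseteq V(G)$, let $\pi(A):=\{v\in V(H)\mid M_v\cap A\ne\emptyset\}$, and note that $A\cap V(H)\subseteq\pi(A)$. If $(A,B)$ is a separation of $G$, then $(\pi(A),\pi(B))$ is a separation of $H$ of no larger order. The \emph{lifting} of an $H$-tangle $\CT'$ consists of all separations $(A,B)$ of $G$ of order less than $k$ with $(\pi(A),\pi(B))\in\CT'$. It is a $G$-tangle~\cite{RS}, and lifting is transitive. Following \cite{ABJKW}, we say that a $G$-tangle \emph{survives} in $H$ if it is the lifting of an $H$-tangle. In particular, $\CT$ survives in $G-e$ if it is contained in a $(G-e)$-tangle.

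\begin{lem}[cf.~\cite{ABJKW}]\label{lem:dissolve}
Let $G'$ arise from $G$ by dissolving $v$. Then every $G$-tangle survives in $G'$, and every $k$-well-linked set not containing $v$ stays $k$-well-linked.
\end{lem}

\begin{proof}
The set $N(v)$ is a clique of $G'$. So every separation of $G'$ becomes a separation of $G$ with the same separator if we add $v$ to a side containing $N(v)$. This proves the second assertion.

Let $\CT$ be a $G$-tangle, and let $\CT'$ consist of the separations $(A,B)$ of $G'$ of order less than $k$ such that $A$ is small for $\CT$. By the observation above, $\CT'$ satisfies \ref{t1}. The set $N[v]$ is small, for otherwise $V(G)\setminus\{v\}$ and the at most two edges at $v$ would violate Lemma~\ref{lem:basic}(2).

Suppose that $(A_i,B_i)\in\CT'$, for $i=1,2,3$, violate \ref{t2}. Then $N(v)\subseteq A_1$, say. By Lemma~\ref{lem:basic}(3), $(A_1\cup\{v\},B_1)\in\CT$. Now $A_1\cup\{v\},A_2,A_3$ violate \ref{t2} in $G$. Hence $\CT'$ is a tangle. Finally, if $(A,B)\in\CT$, then $\pi(B)$ is not small, because every edge of $G$ lies in $A$, $\pi(B)$ or $N[v]$. So $\CT$ is the lifting of $\CT'$.
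\end{proof}

\begin{lem}\label{lem:large}
Let $X$ be $k$-well-linked in $G$ and $|X|\ge3k-2$. Then the separations $(A,B)$ of order less than $k$ with $|A\cap X|\le|A\cap B|$ form a $G$-tangle $\CT_X$. It survives in every topological subgraph in which $X$ is $k$-well-linked.
\end{lem}

\begin{proof}
Axiom \ref{t1} holds by definition, and three small sets contain at most $3k-3$ vertices of $X$. If $(A,B)\in\CT_X$, then $|\pi(B)\cap X|\ge|B\cap X|\ge k$. So $(\pi(A),\pi(B))$ belongs to the tangle that $X$ defines in the topological subgraph.
\end{proof}

\section{Tangles of Order $k$}

The goal of this section is the following theorem. The tools developed for it, Lemma~\ref{lem:delete} and Theorem~\ref{theo:count}, will also give the Decomposition Theorem.

\begin{theo}[Correspondence Theorem]\label{theo:corr}
Every $G$-tangle of order $k\ge3$ survives in a topological subgraph of $G$ that has $O(k^{10})$ edges and is quasi-$k$-connected with slack $104s^{10}$.
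\end{theo}

\subsection{Critical Edges}

A \emph{rooted graph} is a pair $(G,R)$ with $R\subseteq V(G)$. For $U\subseteq V(G)$, the \emph{boundary} $\partial U$ consists of the vertices of $U$ that are roots or have a neighbour outside $U$. With $\overline U:=V(G)\setminus U$ we have $|\partial U|=|R\cup N[\overline U]|-|\overline U|$, so $|\partial U|$ is a submodular function of $U$. Let $\kappa(W)$ be the maximum number of disjoint, possibly trivial, paths from $W$ to $R$. By Menger's theorem,
\begin{equation}\label{eq:menger}
\kappa(W)=\min\{|\partial U|\mid W\subseteq U\subseteq V(G)\}.
\end{equation}
A subscript indicates the graph when necessary.

Let $d\in\{2,3\}$. An edge $e$ is \emph{$d$-critical} in $(G,R)$ if there are sets $W_1,\ldots,W_d\subseteq V(G)$, called \emph{witnesses}, such that
\begin{enumerate}[label=(C.\arabic*),leftmargin=3.2em]
\item\label{c1} every edge of $G-e$ is contained in some $W_i$;
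\item\label{c2} $\kappa_{G-e}(W_i\cup e)>\kappa_{G-e}(W_i)$ for all $i$.
\end{enumerate}
Witnesses may be repeated, so 2-critical edges are 3-critical.

\begin{lem}\label{lem:hered}
If $e$ is $d$-critical in $(G,R)$ and $e\subseteq A\subseteq V(G)$, then $e$ is $d$-critical in $(G[A],\partial A)$.
\end{lem}

\begin{proof}
Let $\partial'$ be the boundary in $(G-e,R)$. On subsets of $A$ it agrees with the boundary in $(G[A]-e,\partial A)$. Enlarge each witness $W_i$ to a set $U_i$ with $|\partial'U_i|=\kappa_{G-e}(W_i)$. Let $(U_i\cap A)\cup e\subseteq U\subseteq A$. By \ref{c2}, we have $|\partial'(U\cup U_i)|>|\partial'U_i|$. So submodularity gives
\[
|\partial'U|>|\partial'(U\cap U_i)|=|\partial'(U_i\cap A)|.
\]
By \eqref{eq:menger}, the sets $U_i\cap A$ are witnesses in $(G[A],\partial A)$.
\end{proof}

\subsection{Deleting an Edge}

Let $R\subseteq A\subseteq V(G)$. We call $(G[A],R)$ a \emph{part} of $G$ if no vertex of $Y:=A\setminus R$ has a neighbour outside $A$. In this subsection we fix such a part and an edge $e\in E[A]$.

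In the next lemma we allow loops, possibly several, at vertices outside $Y$. Loops do not count as edges of $G[A]$ or of any set $E[U]$.

\begin{lem}[Exchange Lemma]\label{lem:exchange}
Suppose that $e$ is not $d$-critical in $(G[A],R)$. Then for every partition of $E(G-e)$ into possibly empty sets $F_1,\ldots,F_d$ there is a partition of $E(G)$ into possibly empty sets $F_1',\ldots,F_d'$ such that, for all $i$,
\[
F_i'\setminus E[A]=F_i\setminus E[A]\quad\text{and}\quad\lambda_G(F_i')\le\lambda_{G-e}(F_i).
\]
\end{lem}

\begin{proof}
Let $\kappa$ and $\partial$ refer to $(G[A]-e,R)$. The sets $W_i:=V(F_i)\cap A$ satisfy \ref{c1}, so one of them fails \ref{c2}, say $W_1$. By \eqref{eq:menger}, there is a set $U$ with $W_1\cup e\subseteq U\subseteq A$ and $|\partial U|=\kappa(W_1)$. Take $\kappa(W_1)$ disjoint paths from $W_1$ to $R$ and stop each at its first vertex in $\partial U$. This gives disjoint paths $Q_w\subseteq G[U]-e$ from $W_1$ to $w$, one for each $w\in\partial U$.

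Let $F_1':=F_1\cup E[U]$, and let $F_i':=F_i\setminus E[U]$ for $i\ge2$. We claim that
\[
\lambda_G(F\setminus E[U])\le\lambda_{G-e}(F)\qquad\text{for all }F\subseteq F_2\cup\dots\cup F_d .
\]
Applied to each of $F_2,\ldots,F_d$ and to their union, this proves the lemma.

A vertex outside $U$ is incident with no edge of $E[U]$, so it contributes equally to both sides. Let $w\in U$ contribute to the left-hand side. Then $w$ is incident with an edge of $F$ that is a loop or leaves $U$. If this edge is a loop or leaves $A$, then $w\in R$. So in all cases $w\in\partial U$. The path $Q_w$ starts at an endvertex of an edge of $F_1$ and ends at an endvertex of an edge of $F$. It therefore contains a vertex that contributes to the right-hand side. As the paths $Q_w$ are disjoint and lie in $U$, the claim follows.
\end{proof}

\begin{cor}\label{cor:exchange}
Suppose that $e$ is not 2-critical in $(G[A],R)$. Then for every separation $(C,D)$ of $G-e$ there is a separation $(C',D')$ of $G$ of no larger order with $C\setminus Y\subseteq C'$ and $D\setminus Y\subseteq D'$.
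\end{cor}

\begin{proof}
Attach a red loop to each vertex of $C\setminus Y$ and a blue loop to each vertex of $D\setminus Y$. Let $F_1$ consist of the red loops and the edges in $E[C]\setminus\{e\}$. Let $F_2$ consist of the blue loops and all other edges except $e$. Then $V(F_1)\cap V(F_2)\subseteq C\cap D$. Apply the Exchange Lemma, and take a separation of order $\lambda(F_1')$ whose sides contain $V(F_1')$ and $V(F_2')$.
\end{proof}

\begin{lem}\label{lem:delete}
Suppose that $e$ is not 3-critical in $(G[A],R)$.
\begin{enumerate}
\item Every $k$-well-linked set of $G$ that is disjoint from $Y$ is $k$-well-linked in $G-e$.
\item Every $G$-tangle $\CT$ for which $A$ is small survives in $G-e$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is immediate from Corollary~\ref{cor:exchange}.

For (2), let $\CT'$ consist of the separations $(C,D)$ of $G-e$ of order less than $k$ such that $C\setminus Y$ is small for $\CT$. Then $\CT\subseteq\CT'$, and $\CT'$ satisfies \ref{t1} by Corollary~\ref{cor:exchange}.

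Suppose that $(C_i,D_i)\in\CT'$, for $i=1,2,3$, violate \ref{t2}. The sets $F_i:=E[C_i]\setminus\{e\}$ cover $E(G-e)$ and satisfy $\lambda_{G-e}(F_i)<k$. If two of them intersect, then by \eqref{eq:posi} we can remove the intersection from one of them and retain these properties. So we can shrink them to a partition. Let $F_1',F_2',F_3'$ be given by the Exchange Lemma. Every edge that meets $Y$ lies in $A$, so
\[
F_i'\subseteq E[C_i\setminus Y]\cup E[A].
\]
By Lemma~\ref{lem:basic}(2), the set $V(E(G)\setminus F_i')$ is not small. Since $\lambda_G(F'_i)<k$, it follows that $V(F_i')$ is small. But now the three sets $V(F_i')$ contradict Lemma~\ref{lem:basic}(2).
\end{proof}

\subsection{The Rank of a Rooted Graph}

Let $(G,R)$ be a rooted graph, $V:=V(G)$ and $r:=|R|$. A \emph{weighting} is a real matrix $b=(b_{vw})$ with rows $V\setminus R$ and columns $V$ such that $b_{vw}=0$ for $w\notin N[v]$ and the submatrix with columns $V\setminus R$ is nonsingular. It determines a unique map $p\colon V\to\mathbb R^R$ that sends the roots to the unit vectors and satisfies
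\[
\sum_{w\in V}b_{vw}\,p(w)=0\qquad\text{for all }v\in V\setminus R.
\]
We call $p$ a \emph{placement}. It is \emph{generic} if the entries $b_{vw}$ with $w\in N[v]$ are algebraically independent over $\mathbb Q$.

\begin{lem}[Mason~\cite{Mas}]\label{lem:mason}
If $p$ is generic, then $p(W)$ spans a space of dimension $\kappa(W)$, for all $W\subseteq V$.
\end{lem}

\begin{proof}
The coordinate functions of $p$ form a basis of the kernel of $b$. So if $|W|=r$, then $p(W)$ is a basis of $\mathbb R^R$ if and only if the columns $V\setminus W$ of $b$ are independent. By genericity, this holds if and only if there is a bijection $\sigma\colon V\setminus R\to V\setminus W$ with $\sigma(v)\in N[v]$ for all $v$. Iterating $\sigma$ from $W$ yields $r$ disjoint paths to $R$. Conversely, such paths yield a bijection $\sigma$ that fixes all vertices not on them. Thus the bases are the $r$-element sets that can be linked to $R$. Independent sets and sets that can be linked to $R$ both extend to such $r$-element sets by adding roots, so these two families coincide.
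\end{proof}

Fix $d$. A \emph{form} is a homogeneous polynomial of degree $d$ on $\mathbb R^R$. The space of forms has dimension at most $r^d$. We shall use the following observation twice.

\begin{lem}\label{lem:form}
Let $L,L_1,\ldots,L_d$ be subspaces with $L\not\subseteq L_i$ for all $i$. Then some form vanishes on $L_1\cup\dots\cup L_d$, but not on all of $L$.
\end{lem}

\begin{proof}
For each $i$, choose a linear function that vanishes on $L_i$ but not on all of $L$, and take the product.
\end{proof}

For a map $p\colon V\to\mathbb R^R$ and an edge $f=uv$, let $L_f$ be the span of $p(u)$ and $p(v)$. The \emph{rank} of $p$ is the codimension of the space of forms that vanish on all $L_f$. A form vanishes on $L_{uv}$ if and only if it vanishes at the points $p(u)+jp(v)$ for $j=0,\ldots,d$. So the rank of $p$ is the rank of a matrix whose entries are integer polynomials in the coordinates of $p$. In particular, it does not decrease under sufficiently small perturbations of $p$.

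Let $\rho(G,R)$ be the maximum rank of a placement. Then $0\le\rho(G,R)\le r^d$. Every generic placement attains the maximum, because $p$ is a rational function of $b$ over $\mathbb Q$.

\begin{lem}[Rank Lemma]\label{lem:rank}
Let $(G,R)$ be a rooted graph.
\begin{enumerate}
\item $\rho(G-e,R)\le\rho(G,R)$ for every edge $e$, and the inequality is strict if $e$ is $d$-critical.
\item If $G'$ arises from $G$ by deleting an isolated vertex $u\notin R$, or by contracting a vertex $u\notin R$ onto a neighbour $v$, then $\rho(G',R)\le\rho(G,R)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A generic placement $p$ of $G-e$ is also a placement of $G$, which gives the inequality. If $e$ has witnesses $W_i$, then by \ref{c2} and Lemma~\ref{lem:mason}, the span of $p(W_i)$ does not contain $L_e$. By \ref{c1} and Lemma~\ref{lem:form}, some form vanishes on all $L_f$ with $f\ne e$, but not on $L_e$. So $p$ has larger rank in $G$ than in $G-e$.

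(2) An isolated non-root is mapped to $0$ and plays no role. For the contraction, let $b'$ be a weighting of $G'$ with placement $p'$. We set up equations for $G$. For a non-root $w\ne u,v$ we keep the equation given by $b'$, except that we replace $p(v)$ by $p(u)$ if $wv\notin E(G)$.

If $v\in R$, we use $p(u)-p(v)=0$ as the equation of $u$. The unique solution is the extension $p_0$ of $p'$ by $p_0(u):=p'(v)$. Every space $L_f$ of $p'$ also occurs for $p_0$, so the rank of $p_0$ is at least that of $p'$.

If $v\notin R$, write row $v$ of $b'$ as $\alpha+\alpha'$, where $\alpha$ is supported on $N_G[v]\setminus\{u\}$ and $\alpha'$ on $N_G(u)\setminus\{v\}$. For $\varepsilon\ne0$, we give $v$ and $u$ the equations
\[
p(v)-p(u)+\varepsilon\sum_w\alpha_wp(w)=0,\qquad
p(u)-p(v)+\varepsilon\sum_w\alpha'_wp(w)=0 .
\]
Replacing the first by $\sum_w(\alpha_w+\alpha'_w)p(w)=0$ gives an equivalent system. At $\varepsilon=0$, this new system has the unique solution $p_0$. So for small $\varepsilon\neq0$ it is nonsingular, and its solutions are placements of $G$ that converge to $p_0$. Their rank is eventually at least that of $p_0$, and hence at least that of $p'$.
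\end{proof}

\subsection{Counting Critical Edges}

Call a rooted graph \emph{$d$-reduced} if all its edges are $d$-critical and all non-roots have degree at least $3$. An edge $f$ is \emph{essential} for a vertex set $W$ if $\kappa_{G-f}(W)<\kappa_G(W)$.

\begin{lem}[Chain Lemma]\label{lem:chain}
Let $(G,R)$ be $d$-reduced and $r:=|R|$. For every $W\subseteq V(G)$, at most $r(r^d+1)$ edges are essential for $W$.
\end{lem}

\begin{proof}
Fix $s:=\kappa(W)\le r$ disjoint paths from $W$ to $R$. Every essential edge lies on one of them. Let $P$ be one of the paths, let $f_1,\ldots,f_\ell$ be its essential edges in the order from $W$ to $R$, and let $a_j$ be the earlier endvertex of $f_j$. We show that $\ell\le r^d+1$.

Call a set $U\supseteq W$ \emph{tight} if $|\partial U|=s$. By \eqref{eq:menger} and submodularity, unions of tight sets are tight. If $U$ is tight, then each of our $s$ paths contains exactly one vertex of $\partial U$, and it meets $U$ precisely in its initial segment up to that vertex.

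For each $j$, choose $U_j\supseteq W$ with $|\partial_{G-f_j}U_j|<s$. Restoring $f_j$ adds at most one vertex to the boundary. So $U_j$ is tight, exactly one endvertex of $f_j$ lies in $U_j$, and this endvertex is not in $\partial_{G-f_j}U_j$. It must be $a_j$. Thus $a_j\notin R$, and all edges at $a_j$ except $f_j$ lie in $U_j$. The set $A_j:=U_1\cup\dots\cup U_j$ is tight and meets $P$ in the segment that ends in $a_j$.

Let $j<\ell$. Since $a_{j+1}$ has degree at least $3$, it is incident with an edge $g$ that is on none of our paths. This edge lies in $A_{j+1}$, but not in $A_j$. Hence $G[A_{j+1}]-g$ contains $G[A_j]$ and the $s$ path segments from $\partial A_j$ to $\partial A_{j+1}$. Delete everything else, and contract each segment onto its end in $\partial A_{j+1}$. The resulting rooted graph is isomorphic to $(G[A_j],\partial A_j)$. By Lemma~\ref{lem:hered}, $g$ is $d$-critical in $(G[A_{j+1}],\partial A_{j+1})$. So the Rank Lemma gives
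\[
\rho(G[A_j],\partial A_j)\le\rho(G[A_{j+1}]-g,\partial A_{j+1})<\rho(G[A_{j+1}],\partial A_{j+1}).
\]
All these ranks are integers between $0$ and $s^d$, and the bound follows.
\end{proof}

The Chain Lemma lets us select many critical edges that do not interfere with each other. Lowering all their capacities slightly will allow us to treat them with a single placement.

\begin{theo}\label{theo:count}
A 3-reduced graph with $r$ roots has at most $104r^{10}$ edges and at most $104r^{10}$ vertices. A 2-reduced graph with $r$ roots has at most $36r^7$ edges.
\end{theo}

\begin{proof}
Let $(G,R)$ be $d$-reduced. If $r=0$, then no edge is critical, so $G$ is empty. Let $r\ge1$ and $M:=r(r^d+1)$.

Fix witnesses $W^e_1,\ldots,W^e_d$ for every edge $e$. Say that $e$ \emph{needs} $f$ if $f$ is essential for one of the sets $W_i^e\cup e$. No edge needs itself, because a path from $W_i^e\cup e$ to $R$ can be shortened to avoid $e$. By the Chain Lemma, every edge needs at most $dM$ others. By Tur\'an's theorem, there is a set $F\subseteq E(G)$ with
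\begin{equation}\label{eq:F}
|F|\ge|E(G)|/(2dM+1)
\end{equation}
in which no edge needs another.

Let $G^*$ arise from $G$ by subdividing each $f\in F$ by a vertex $x_f$. Give the vertices $x_f$ weight $r$ and all other vertices weight $r+1$. Let $\mu(W)$ be the minimum weight of a vertex set that meets all paths from $W$ to $R$ in $G^*$.

\medskip\noindent\emph{Claim.} $\mu(W_i^e\cup e)>\mu(W_i^e)$ for all $e\in F$ and all $i$.

\smallskip\noindent\emph{Proof.}
Let $W:=W_i^e$ and $s:=\kappa_{G-e}(W)$. By \ref{c2}, we have $s+1\le\kappa_G(W\cup e)\le r$. A minimum separator between $W$ and $R$ in $G-e$, together with $x_e$, shows that
\[
\mu(W)\le s(r+1)+r<(s+1)(r+1).
\]
Now let $S$ meet all paths from $W\cup e$ to $R$ in $G^*$. Then $|S|\ge s+1$. If $|S|\ge s+2$, then $S$ has weight at least $(s+2)r\ge(s+1)(r+1)$. Suppose that $|S|=s+1$. If $x_f\in S$, then $\kappa_{G-f}(W\cup e)\le s$, so $e$ needs $f$, contrary to the choice of $F$. Hence $S$ contains no $x_f$ and has weight $(s+1)(r+1)$.
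\hfill$\lrcorner$

\medskip
Form a graph $\hat G$ by replacing each vertex of $G^*$ by as many copies as its weight, and joining two copies whenever the originals are adjacent. Let $\hat W$ denote the set of copies of the vertices in $W$. A vertex set meets all paths from $\hat W$ to $\hat R$ if and only if the vertices all of whose copies it contains meet all paths from $W$ to $R$ in $G^*$. So $\kappa(\hat W)=\mu(W)$ in the rooted graph $(\hat G,\hat R)$, which has $r^2+r$ roots.

Let $p$ be a generic placement of $(\hat G,\hat R)$, and let $L(W)$ be the span of $p(\hat W)$. Let $e\in F$. By the claim and Lemma~\ref{lem:mason}, $L(e)\not\subseteq L(W_i^e)$ for all $i$. By \ref{c1}, every $L(f)$ with $f\in F\setminus\{e\}$ is contained in some $L(W_i^e)$. So Lemma~\ref{lem:form} gives a form $\Phi_e$ that vanishes on all these $L(f)$, but not on $L(e)$. The forms $\Phi_e$, for $e\in F$, are therefore linearly independent, and $|F|\le(r^2+r)^d$. With \eqref{eq:F} we obtain
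\[
|E(G)|\le(2dM+1)(r^2+r)^d\le(4d+1)\,2^d\,r^{3d+1}.
\]
This gives both edge bounds. The vertex bound follows from $|V(G)|\le r+\frac23|E(G)|$.
\end{proof}

\subsection{The Subgraph of the Tangle}

\begin{proof}[Proof of the Correspondence Theorem~\ref{theo:corr}]
Among the topological subgraphs of $G$ in which the tangle survives, choose $H$ with $|V(H)|+|E(H)|$ minimum. Let $\CT$ be an $H$-tangle that lifts to the given one. By Lemma~\ref{lem:dissolve}, $H$ has minimum degree at least $3$. For $(A,B)\in\CT$, the part $(H[A],A\cap B)$ is 3-reduced by Lemma~\ref{lem:delete}(2). So Theorem~\ref{theo:count} gives the asserted slack, and it shows that every small set contains at most $q:=104k^{10}$ edges.

It remains to bound $h:=|E(H)|$. We may assume that $h\ge256q$. Draw $\ell:=\lceil k\log_2h\rceil$ edges independently and uniformly at random. Call a vertex set \emph{light} if it contains fewer than $\ell/4$ of the drawn edges, counted with multiplicity. A fixed small set fails to be light with probability at most $2^\ell\cdot256^{-\ell/4}=2^{-\ell}\le h^{-k}$. By Lemma~\ref{lem:basic}(4), every small set is contained in one of the small sets $V(H)\setminus C(S)$ with $|S|<k$. There are at most $(|V(H)|+1)^{k-1}\le h^{k-1}$ of these. So we can fix an outcome in which all small sets are light. Let $R$ be the set of endvertices of the drawn edges.

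Suppose that some edge $e$ is not 2-critical in $(H,R)$. Let $\CT'$ consist of the separations $(C,D)$ of $H-e$ of order less than $k$ with $C$ light. Then $\CT\subseteq\CT'$. By Corollary~\ref{cor:exchange}, applied with $A=V(H)$, for every separation $(C,D)$ of $H-e$ of order less than $k$ one of $C\cap R$ and $D\cap R$ is small. So $\CT'$ satisfies \ref{t1}. The set $e$ is small and hence light. Thus, given any three light sets, some drawn edge is different from $e$ and lies in none of them. So $\CT'$ satisfies \ref{t2}. This means that $\CT$ survives in $H-e$, contrary to the choice of $H$.

Hence $(H,R)$ is 2-reduced, and Theorem~\ref{theo:count} gives $h\le36(2\ell)^7=O(k^7\log^7h)$. Since $\log^7h=O(h^{3/10})$, it follows that $h=O(k^{10})$.
\end{proof}

For $k\ge3$, a graph has a tangle of order $k$ if and only if its branch width is at least $k$~\cite{RS}. This gives the following.

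\begin{cor}
For $k\ge3$, every graph of branch width at least $k$ has a topological subgraph of branch width at least $k$ with $O(k^{10})$ edges. In particular, the excluded minors for the graphs of branch width less than $k$ have $O(k^{10})$ edges.
\end{cor}

\section{Decomposition into Quasi-$k$-Connected Components}

\subsection{The Decomposition}

We first combine Theorems~\ref{theo:lean} and \ref{theo:tot}. The uncrossing argument is the one behind Korhonen's ``doubly well-linked'' separations~\cite{Kor}, which go back to \cite{RS}.

\begin{lem}\label{lem:tree}
Every graph $G$ has a tree decomposition of adhesion less than $k$ such that all bags are $k$-well-linked in $G$ and distinct tangles point to distinct nodes.
\end{lem}

\begin{proof}
Let $(T,\beta)$ be given by Theorem~\ref{theo:tot}. Its adhesion is less than $k$. For each node $t$, let $G_t$ arise from $G[\beta(t)]$ by turning the adhesion sets at $t$ into cliques. Substitute for $t$ the decomposition of $G_t$ from Theorem~\ref{theo:lean}. Any two tangles are still distinguished at some tree edge, so they point to different nodes.

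To see that the new bags are $k$-well-linked in $G$, let $(C,D)$ be a separation of $G$. It suffices to find a separation of $G_t$ of no larger order whose sides contain $C\cap\beta(t)$ and $D\cap\beta(t)$.

Let $s$ be a neighbour of $t$, let $(A,B):=(A_{st},A_{ts})$, and let $S:=A\cap B$. Put $x:=|A\cap C\cap D|$. We claim that $|S\cap C|\le x$ or $|S\cap D|\le x$. There are tangles $\CT_1\ni(A,B)$ and $\CT_2\ni(B,A)$ that agree on all separations of order less than $|S|$. The separations $(A\cap C,B\cup D)$ and $(A\cap D,B\cup C)$ have orders $|S\setminus D|+x$ and $|S\setminus C|+x$. If the claim fails, both orders are less than $|S|$. Then both separations lie in $\CT_1$ by Lemma~\ref{lem:basic}(3), and hence in $\CT_2$. Together with $(B,A)$ they violate \ref{t2}. This proves the claim.

Say $|S\cap C|\le x$. We replace $(C,D)$ by $(C\cap B,D\cup A)$, which has order $|C\cap D|-x+|S\cap C|\le|C\cap D|$. Neither side loses a vertex of $\beta(t)$, and $S$ is now contained in one side. After doing this for all neighbours of $t$ in turn, every adhesion set at $t$ is contained in one side. The restriction to $\beta(t)$ is then the desired separation of $G_t$.
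\end{proof}

\begin{proof}[Proof of the Decomposition Theorem~\ref{theo:dec}]
Let $c:=104\cdot7^{10}$, and let $(T,\beta)$ be given by Lemma~\ref{lem:tree}. Fix a node $t$, and let $X:=\beta(t)$. If $|X|\ge3k-2$, then the tangle $\CT_X$ of Lemma~\ref{lem:large} points to $t$, and so it is the only tangle that does. Call $t$ \emph{exceptional} if $|X|\le3k-3$ and some tangle $\CT$ points to $t$ nevertheless.

Choose a topological subgraph $H$ of $G$ with $|V(H)|+|E(H)|$ minimum such that $X\subseteq V(H)$ is $k$-well-linked in $H$ and, if $t$ is exceptional, $\CT$ is the lifting of an $H$-tangle $\CT'$. By Lemma~\ref{lem:dissolve}, all vertices in $V(H)\setminus X$ have degree at least $3$. Call a separation $(A,B)$ of $H$ of order $s<k$ \emph{inward} if either $t$ is exceptional and $(A,B)\in\CT'$, or $t$ is not exceptional and $|A\cap X|\le s$. At least one of $(A,B)$ and $(B,A)$ is inward.

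\medskip\noindent\emph{Claim 1.} For every component $C$ of $G\setminus X$, the pair $(N_G[C]\cap V(H),V(H)\setminus C)$ is an inward separation of $H$.

\smallskip\noindent\emph{Proof.}
The edges of $H$ correspond to paths of $G$ with no inner vertex in $X$, so the pair is a separation. Its separator $N_G(C)$ lies in an adhesion set and contains all vertices of $X$ on the first side. This settles the non-exceptional case. In the exceptional case, $N_G[C]$ is small for $\CT$. Hence $N_G[C]\cap V(H)$ is small for $\CT'$, and Lemma~\ref{lem:basic}(3) applies.
\hfill$\lrcorner$

\medskip\noindent\emph{Claim 2.} If $(A,B)$ is inward and has order $s$, then $|A\cap X|\le6s$.

\smallskip\noindent\emph{Proof.}
We may assume that $t$ is exceptional. If $2s\ge k$, then $|X|\le6s$. So let $2s<k$, and suppose that $|A\cap X|>s$. Then $|B\cap X|\le s$, and $S:=(A\cap B)\cup(B\cap X)$ has fewer than $k$ elements. Apply Lemma~\ref{lem:basic}(4) to $\CT'$. The component $C(S)$ of $H\setminus S$ avoids $A$ and $S$, and therefore it avoids $X$. So it lies in a component $C$ of $G\setminus X$, and by Claim~1 the set $N_H[C(S)]$ is small. Together with $V(H)\setminus C(S)$, this contradicts Lemma~\ref{lem:basic}(2).
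\hfill$\lrcorner$

\medskip
Let $(A,B)$ be inward of order $s$, and let $R:=(A\cap B)\cup(A\cap X)$. Then $|R|\le7s$. By Lemma~\ref{lem:delete} and the minimality of $H$, the part $(H[A],R)$ is 3-reduced. So Theorem~\ref{theo:count} gives $|A|\le cs^{10}$. Thus $H$ is quasi-$k$-connected with slack $cs^{10}$, and by Claim~1 it has at most $ck^{10}$ vertices in each component of $G\setminus X$.

Let $H_t:=H\cup G[X]$. This is still a topological subgraph of $G$, with the same branch sets. Every separation of $H_t$ is a separation of $H$, so (1) and (2) hold. If $t$ is exceptional, then the separations of $H_t$ in $\CT'$ form an $H_t$-tangle that lifts to $\CT$. If $|X|\ge3k-2$, then $\CT_X$ survives in $H_t$ by Lemma~\ref{lem:large}. This proves (3).
\end{proof}

\subsection{Limits}

Theorem~\ref{theo:dec} departs from Grohe's theorem in two ways: the components are not torsos, and the slack grows with the order. Both are necessary.

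\begin{prop}\label{prop:torso}
For every $k\ge5$ and every function $f$, there is a planar graph $G$ that has no tree decomposition whose torsos are all minors of $G$ and quasi-$k$-connected with slack $f$.
\end{prop}

\begin{proof}
Let $G$ consist of a long cycle and two further vertices, each adjacent to all vertices of the cycle. Then $G$ is planar and 4-connected, and it has a separation of order $4$ with more than $f(4)$ vertices strictly on each side. So $V(G)$ cannot be a bag. As $G$ has minimum degree $4$, some bag $X$ has at least five vertices. Its torso is 4-connected, and it contains a $K_4$ in the neighbourhood of any component of $G\setminus X$. A fan of four paths from a fifth vertex to this $K_4$ completes a subdivision of $K_5$. So the torso is not a minor of $G$.
\end{proof}

\begin{prop}\label{prop:lower}
There is an $\varepsilon>0$ such that for all large $k$, every planar graph $H$ with a tangle of order $k$ has a separation $(A,B)$ of order less than $k$ with $|A\setminus B|,|B\setminus A|\ge\varepsilon k^2$.
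\end{prop}

\begin{proof}
Planar graphs on $n$ vertices have branch width $O(\sqrt n)$, so $|V(H)|\ge\delta k^2$ for some constant $\delta>0$. We iterate the planar separator theorem, as in \cite{Fre}, starting with $Y=V(H)$.

Suppose that $y:=|Y|\ge10^8$ and $|N(Y)|\le100\sqrt y$. Then $|N[Y]|\le1.01y$. By \cite{LT}, we can partition $N[Y]$ into sets $Z_1,S,Z_2$ with no edge between $Z_1$ and $Z_2$, with $|S|\le3\sqrt y$, and with $|Z_i|\le0.68y$. The sets $Y_i:=Y\cap Z_i$ have at least $0.3y$ elements each, and $|N(Y_1)|+|N(Y_2)|\le106\sqrt y$. So $|N(Y_i)|\le53\sqrt y\le100\sqrt{|Y_i|}$ for some $i$, and we continue with $Y_i$.

Let $\gamma:=\min\{\delta/2,10^{-5}\}$. For large $k$, we reach a set $Y$ with $0.3\gamma k^2\le|Y|\le\gamma k^2$ and $|N(Y)|<k$. The separation $(N[Y],V(H)\setminus Y)$ is as required.
\end{proof}

Large grids have tangles of order $k$. Hence the exponent in Theorem~\ref{theo:dec}(2) must be at least $2$, even if the $H_t$ may be arbitrary minors.

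\section{Quasi-4-Connected Components in Linear Time}

In this section we prove Theorem~\ref{theo:lin}. We use three standard facts about torsos. A torso of a torso of $G$ is a torso of $G$. Every separation of $\torso GX$ extends to a separation of $G$ with the same separator, by adding each component of $G\setminus X$ to a side that contains its neighbourhood. Consequently, torsos of 3-connected graphs are 3-connected if they have at least four vertices.

Consider a tree decomposition of a 3-connected graph in which every edge induces a proper separation of order $3$. Its torsos arise from the bags by turning the adhesion sets into triangles, and each torso is a triangle or 3-connected. We call such a decomposition \emph{good} if all its torsos are faithful minors of the graph. The following criterion is due to Grohe~\cite{Gro}, and the short proof is from \cite{CK4}.

\begin{lem}\label{lem:triangle}
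Let $G$ be 3-connected, and let $X\subseteq V(G)$ be such that every component of $G\setminus X$ has exactly three neighbours. For each such neighbourhood $S$, let $Y_S$ be the union of the components with neighbourhood $S$. If for each $S$ either $|Y_S|\ge2$ or $S$ is not independent, then $\torso GX$ is a faithful minor of $G$.
\end{lem}

\begin{proof}
The graph $G[Y_S\cup S]$ is connected, and the vertices of $Y_S$ have degree at least $3$ in it. If it were a tree, it would have at most three leaves and would thus be a star with leaf set $S$. This is excluded, so it contains a cycle. There are three disjoint paths from $S$ to this cycle, and they stay in $Y_S\cup S$. Contracting the paths and three arcs of the cycle onto $S$ yields a triangle on $S$. The sets $Y_S$ are disjoint, so we can do this for all $S$ at once.
\end{proof}

The algorithm has three stages, each of which improves the connectivity of the torsos. Call a 3-connected graph \emph{almost 4-connected} if every separation $(A,B)$ of order $3$ satisfies $|A\setminus B|\le4$ or $|B\setminus A|\le4$.

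\begin{lem}\label{lem:stage1}
Given a 3-connected graph $G$ with at least nine vertices, we can compute in linear time a good decomposition whose torsos are almost 4-connected.
\end{lem}

\begin{proof}
Apply Theorem~\ref{theo:lean} with $k=4$. In one traversal of the tree, contract edges until no bag is contained in an adjacent bag. Then every edge induces a proper separation of order $3$, and all bags have at least four vertices. If $|A_{st}\setminus A_{ts}|=1$, then $s$ is a leaf with a bag of size $4$. We merge each such leaf into its neighbour $t$, unless another edge at $t$ has the same adhesion set. By Lemma~\ref{lem:triangle}, the resulting decomposition is good.

A new bag has the form $X\cup I$, where $X$ is 4-well-linked in $G$, and the neighbourhoods of the vertices in $I$ are pairwise distinct 3-element subsets of $X$. Take a separation of order $3$ of its torso and extend it to a separation $(A,B)$ of $G$. Then $|A\cap X|\le3$, say. Every vertex of $I$ in $A\setminus B$ has neighbourhood $A\cap X$, so there is at most one. Hence $A\setminus B$ contains at most four vertices of the bag.
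\end{proof}

\begin{lem}\label{lem:stage2}
Given an almost 4-connected graph $G$ with at least nine vertices, we can compute in linear time a good decomposition whose torsos are quasi-4-connected or have at most seven vertices.
\end{lem}

\begin{proof}
Let $\CY$ be the family of all sets $Y$ with $2\le|Y|\le4$ and $|N(Y)|=3$. For $Y\in\CY$, at least two vertices lie outside $N[Y]$. So every component of $G[Y]$ has neighbourhood $N(Y)$.

We can list $\CY$ in linear time. A connected set with at most four vertices and three neighbours consists of vertices of degree at most $6$. So all such sets are found by a search of bounded size from each vertex. We group them by their neighbourhoods, using radix sort. A group has at most nine members, because ten would yield a separation of order $3$ with at least five vertices strictly on each side. The members of $\CY$ are unions within a group.

Go through $\CY$ in order of non-increasing size, and select $Y$ if it is disjoint from $N[Y']$ for all sets $Y'$ selected before. Let $X$ be the set of vertices in no selected set. We return the star with central bag $X$ and a leaf bag $N[Y]$ for each selected $Y$. It is good by Lemma~\ref{lem:triangle}, and the leaf bags have at most seven vertices.

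Suppose that $\torso GX$ has a separation of order $3$ with at least two vertices strictly on each side. Extend it to a separation $(A,B)$ of $G$ by adding each selected set to a side that contains its neighbourhood. Then $Y:=A\setminus B$ belongs to $\CY$, say, and $Y$ meets $X$. Every selected set is either a proper subset of $Y$ or contained in $B\setminus A$. The sets $Y'$ selected before $Y$ was examined are at least as large as $Y$, so they are of the second kind and satisfy $N[Y']\subseteq B$. Hence $Y$ was selected, which contradicts $Y\cap X\ne\emptyset$.
\end{proof}

\begin{lem}\label{lem:stage3}
Given a quasi-4-connected graph $G$ with at least nine vertices, we can compute in linear time a good decomposition whose torsos are internally 4-connected or have at most eight vertices.
\end{lem}

\begin{proof}
We grow an independent set $I$ of vertices of degree $3$, starting with $I=\emptyset$. Let $G_I:=\torso G{V(G)\setminus I}$. This graph arises from $G\setminus I$ by turning the sets $N(y)$, for $y\in I$, into triangles. A vertex $y\notin N[I]$ is \emph{eligible} if it has degree $3$ in $G$ and two of its neighbours are adjacent in $G_I$. As long as $G_I$ has at least nine vertices and there is an eligible vertex, we add one to $I$. By Lemma~\ref{lem:triangle}, applied to the current graph $G_I$ in each step, $G_I$ remains a faithful minor of $G$.

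We return the star with central bag $V(G)\setminus I$ and leaf bags $N[y]$ for $y\in I$. Lemma~\ref{lem:triangle} also applies to the leaf bags, so this decomposition is good.

Suppose that the final graph $G_I$ has at least nine vertices. Take a proper separation of $G_I$ of order $3$, with separator $S$, and extend it to $G$. One side of the extension has a single vertex $y$ outside $S$. The same then holds in $G_I$, and $N_G(y)=S$. Hence $y\notin N[I]$. As $y$ is not eligible, $S$ is independent in $G_I$. So $G_I$ is internally 4-connected.

For the running time, list the three pairs of neighbours of each vertex of degree $3$, and radix sort them together with the edges of $G$. For each listed pair, this tells us whether it is an edge and which vertices of degree $3$ are adjacent to both its elements. We put a pair on a queue when it first is an edge of $G_I$. When we take it off, we scan its vertices and add those that are still outside $N[I]$, subject to the size condition. Each pair is scanned once, and a vertex in $N[I]$ never becomes eligible again. So this takes linear time.
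\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lin}]
By \cite{HT}, we can compute in linear time a tree decomposition of adhesion at most $2$, together with its torsos, such that each torso is a topological subgraph of $G$ that is 3-connected or complete of order at most $3$. The adhesion sets are cliques in the torsos.

We refine this decomposition in three rounds. In each round, we substitute a good decomposition for every torso with at least nine vertices, using Lemmas~\ref{lem:stage1}, \ref{lem:stage2} and \ref{lem:stage3} in this order. All torsos remain faithful minors of $G$, and afterwards those with at least nine vertices are internally 4-connected.

If a smaller 3-connected torso is not internally 4-connected, then it has a proper separation of order $3$ whose separator is not independent, or which has at least two vertices strictly on each side. By Lemma~\ref{lem:triangle}, this gives a good decomposition into two smaller torsos. We repeat this step until none applies, which takes constant time for each torso with at most eight vertices.

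It remains to account for the bookkeeping. The decompositions returned by the three lemmas have linear total size. Root such a decomposition and record for each vertex the highest bag that contains it. A clique is contained in the lowest of the bags recorded for its vertices. This lets us place each edge, and each adhesion set of the previous round, in constant time. An edge that lies in several bags lies in an adhesion set at each of them. So we obtain all torsos by adding the triangles on the adhesion sets and removing duplicate edges by radix sort. We renumber the vertices of each torso before processing it. Thus every round takes linear time.
\end{proof}

\section{Conclusions}

We have extended the decomposition into quasi-4-connected components to every order $k$, with components that are topological subgraphs and have polynomial slack. For order $4$, we have reduced the running time from cubic to linear.

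The optimal exponent of the slack lies between $2$ and $10$. Our proof uses 3-critical edges only for the exceptional nodes. At all other nodes, Corollary~\ref{cor:exchange} suffices, and the same argument gives the exponent $7$.

We have made no claim about the time needed to compute the components for $k\ge5$. It would be interesting to know whether linear time suffices for every fixed $k$. For $k=4$, our algorithm inherits the large constant of Theorem~\ref{theo:lean}, and a direct algorithm based on depth-first search would be more practical.

\end{document}
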